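# The Berestycki–Caffarelli–Nirenberg half-space conjecture and Serrin's problem on epigraphs, in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any locally Lipschitz function. We prove that every bounded nonnegative solution of $-\Delta u=f(u)$ in a half-space of $\mathbb R^N$, with zero boundary values, is one-dimensional. This proves the half-space conjecture of Berestycki, Caffarelli and Nirenberg in all dimensions, with no condition on $f(0)$. We also prove that a $C^1$ epigraph bounded from below is a half-space if it carries a bounded solution of Serrin's overdetermined problem with nonzero Neumann datum. For $f\ge0$, we classify the monotone solutions in a half-space with no growth assumption.

## 1. Introduction

Throughout, $N\ge2$, $n=N-1$, $x=(x',x_N)$, $H=\{x_N>0\}$, and $f:[0,\infty)\to\mathbb R$ is locally Lipschitz. We write $u_i=\partial_iu$ and $F(t)=\int_0^tf$. The symbols $\nabla'$, $\Delta'$, $B'_r$ refer to the variable $x'\in\mathbb R^n$.

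### The Dirichlet problem

Consider $u\in C^2(H)\cap C(\overline H)$ satisfying
$$-\Delta u=f(u),\quad u\ge0\ \text{ in }H,\qquad u=0\ \text{ on }\partial H.\tag{D}$$
Berestycki, Caffarelli and Nirenberg [1, 2] conjectured that every bounded positive solution satisfies $f(\sup u)=0$ and depends only on $x_N$. The main known cases are:

- $f(\sup u)\le0$ [1];
- $N=2$, or $N=3$ with $f\in C^1$ and $f(0)\ge0$ [2] (see also [15]);
- $N\le11$, with $f\in C^1$ either nonnegative or changing sign once, from $+$ to $-$ (Dupaigne–Farina [12]);
- all $N$, with $f(0)=0$ and $f$ convex (Chen–Lin–Zou [9]), or with $0\le f\in C^1$, $f(0)=0$ and $f(s)/s$ nondecreasing (Li–Souplet [17]).

For general $f$ with $f(0)<0$, even the monotonicity of positive solutions was known only for $N=2$; see Farina–Sciunzi [14]. Partial results in higher dimensions, including the case $f(u)=u-1$, are in [10].

**Theorem A.** *Every bounded solution of* (D) *depends only on $x_N$. Either it is periodic (possibly zero), or $u_N>0$ in $H$ and $f(\sup u)=0$. Positive solutions are of the second kind.*

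### Serrin's problem

Let $\Omega=\{x_N>g(x')\}$ with $g\in C^1(\mathbb R^n)$. Consider $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ satisfying
$$-\Delta u=f(u),\quad u>0\ \text{ in }\Omega,\qquad u=0,\quad|\nabla u|=c\ \text{ on }\partial\Omega,\tag{S}$$
where $c>0$ is a constant. When $f(0)\ge0$, the value $c=0$ is excluded by Hopf's lemma.

The question whether $\Omega$ must be a half-space goes back to [3]. For Allen–Cahn type nonlinearities there are positive answers, under various hypotheses, in [3, 15, 23]. For general $f$ and bounded $u$, Ros, Ruiz and Sicbaldi [19] settled $N=2$.

Beuvin and Farina [5] studied epigraphs bounded from below, under additional uniformity conditions on $g$. They proved rigidity for a class of Allen–Cahn nonlinearities in all dimensions, and for wider classes of $f$ when $N\le3$. For bounded solutions we remove the restrictions on $N$ and $f$, and the uniformity conditions on $g$.

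**Theorem B.** *If $g$ is bounded from below and* (S) *has a bounded solution $u$, then $g$ is constant and $u$ depends only on $x_N$.*

The lower bound on $g$ cannot be dropped when $N\ge9$, by del Pino–Pacard–Wei [11].

### Unbounded solutions

**Theorem C.** *If $f\ge0$, every solution of* (D) *with $u_N\ge0$ depends only on $x_N$.*

This contains the scalar Liouville theorems for monotone solutions of Dupaigne–Sirakov–Souplet [13] and Li–Souplet [17]. Beuvin and Farina [6, Theorem 1.2] proved it for $N\le9$, assuming $f\in C^1$ and $\liminf_{t\to\infty}f(t)/t>0$, and asked about $N>9$. The solution $x_Ne^{x_1}$ for $f(u)=-u$ shows that neither boundedness in Theorem A nor the sign condition in Theorem C can be dropped.

### The main estimate

All three theorems rest on the following estimate. It plays the role of the Bombieri–De Giorgi–Miranda gradient estimate [7] for minimal graphs.

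**Theorem D.** *Let $\Omega\subset H$ be a $C^1$ epigraph. Let $u\in C^2(\overline\Omega)$ satisfy $-\Delta u=f(u)$ and $u_N>0$ in $\Omega$, with $u=0$ on $\partial\Omega$. Assume that $\Omega=H$, or that $|\nabla u|$ is a positive constant on $\partial\Omega$. If $\int_{\Omega\cap B_R}|\nabla u|^2=O(R^d)$ as $R\to\infty$ for some $d\ge2$, then*
$$|\nabla'u|\le\tfrac12\sqrt{d-2}\;u_N\quad\text{in }\Omega .$$

### Results used

We quote three results.

- **(E1)** If $f(0)\ge0$, a bounded solution $u\not\equiv0$ of (D) satisfies $u_N>0$ in $H$ [2].
- **(E2)** For a solution of (S), one has $g\in C^2$ and $u\in C^2(\overline\Omega)$ ([22]; see [5, §1]). If $u$ is bounded, so is $\nabla u$ [5, §5.1].
- **(E3)** If $f\ge0$, a stable $C^2$ solution of $-\Delta u=f(u)$ in $B_{2r}$ satisfies $\int_{B_r}|\nabla u|^2\le C_Nr^{-N-2}\big(\int_{B_{2r}}|u|\big)^2$ [8, Proposition 2.5]. Solutions with $u_N>0$ are stable.

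Derivatives of solutions, and differences of solutions, solve equations $\Delta v+Vv=0$ with $V\in L^\infty_{\rm loc}$. For such equations we use the standard linear theory [16], the boundary Harnack inequality on a flat boundary (see [4]), and unique continuation from Cauchy data on a piece of hyperplane.

In particular, solutions of (D) belong to $C^2(\overline H)$, and *a solution of* (D) *with $u_N$ constant on $\partial H$ depends only on $x_N$*. Indeed, it has the same Cauchy data as its horizontal translates.

We normalize $\inf g=0$, regard (D) as the case $\Omega=H$, and extend $u$ by zero outside $\Omega$. When $u$ is bounded, we may assume that $f$ is globally $L$-Lipschitz on $\mathbb R$.

## 2. Proof of Theorem D

Assume the hypotheses of Theorem D, except for the growth condition. Fix $m>0$ and $0<\theta<2/\sqrt m$. Choose $q\ge2$ so large that
$$\Big(1+\frac{\theta^2}4\Big)\Big(1+\frac1q\Big)<1+\frac1m.\tag{2.1}$$
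Put $w=u_1$, $h=u_N$ and $G=\{x\in\Omega:h<\theta w\}$. On $G$ define
$$\tau=h/w\in(0,\theta),\qquad\zeta=\theta-\tau .$$
Set $\zeta=0$ outside $G$, and let $d\mu=w^2\zeta^{q+1}dx$.

**Lemma 2.1.** *There is $C_0=C_0(m,\theta,q)$ such that, for every $t>0$ and every compactly supported Lipschitz function $\eta$ on $\mathbb R^N$,*
$$\int\eta^2y^{-m-2}\,d\mu\le C_0\int|\nabla\eta|^2y^{-m}\,d\mu,\qquad y=x_N+t.\tag{2.2}$$
*If $\mu(B_R)=O(R^d)$ for some $d<m+2$, then $G$ is empty.*

*Proof.* We have $u\in W^{3,p}_{\rm loc}(\Omega)$ for all $p<\infty$, and $w\Delta h=h\Delta w$ almost everywhere. Put $Y=e_N-\tau e_1$. In $G$,
$$\operatorname{div}(w^2\nabla\zeta)=0,\qquad\operatorname{div}(w^2Y)=-w^2\zeta_1 .\tag{2.3}$$
The first identity is the usual equation for a quotient of derivatives, as in [2]. The second uses only $w_N=h_1$:
$$\partial_N(w^2)-\partial_1(wh)=wh_1-hw_1=w^2\tau_1 .$$

Let $\alpha=m/(q+1)$ and $s=\zeta/y$. Define
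$$Z=w^2\zeta^qy^{-m}\,(\nabla\zeta-\alpha sY)\ \text{ in }G,\qquad Z=0\ \text{ in }\Omega\setminus G .$$
Since $h>0$, we have $w>0$ on $\overline G\cap\Omega$. Hence $Z$ is continuous in $\Omega$ and belongs to $W^{1,p}_{\rm loc}(\Omega)$. By (2.3),
$$\operatorname{div}Z=w^2\zeta^{q-1}y^{-m}\Big[q|\nabla\zeta|^2+s\big((m\tau+\alpha\zeta)\zeta_1-2m\zeta_N\big)+\alpha(m+1)s^2\Big].$$
Since $0\le m\tau+\alpha\zeta\le m\theta$, the middle term has absolute value at most $m\sqrt{4+\theta^2}\,s|\nabla\zeta|$. Condition (2.1) says exactly that $m^2(4+\theta^2)<4q\alpha(m+1)$. So the bracket is positive definite. With
$$E=w^2\zeta^{q-1}y^{-m}(|\nabla\zeta|^2+s^2)$$
we obtain
$$\operatorname{div}Z\ge C^{-1}E,\qquad|Z|\le CE^{1/2}\,(w^2\zeta^{q+1}y^{-m})^{1/2}.\tag{2.4}$$
Both $E$ and $\operatorname{div}Z$ are locally bounded on $\overline\Omega$, because $w\nabla\zeta=\tau\nabla w-\nabla h$ in $G$.

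We claim that $Z$ is continuous up to $\partial\Omega$, with zero normal component there.

- If $\Omega=H$, this holds because $|Z|\le C|w|$ locally and $w=0$ on $\partial H$.
- Otherwise $\nabla u=c\nu$ on $\partial\Omega$, where $\nu$ is the inner unit normal. Then $h>0$ on $\overline\Omega$, so $Z$ is continuous there. The identity $Y\cdot\nabla u=0$ gives $Y\cdot\nu=0$. Differentiating $|\nabla u|^2=c^2$ tangentially shows that $D^2u\,\nu$ is parallel to $\nabla u$. Hence $w\,\partial_\nu h=h\,\partial_\nu w$, that is, $\partial_\nu\tau=0$.

Apply the divergence theorem to $\eta^2Z$ on $\Omega+\varepsilon e_N$ and let $\varepsilon\to0$. This gives
$$\int_\Omega\eta^2\operatorname{div}Z=-2\int_\Omega\eta\,Z\cdot\nabla\eta .$$
By (2.4) and Cauchy–Schwarz, $\int\eta^2E\,dx\le C_0\int|\nabla\eta|^2y^{-m}d\mu$. This implies (2.2).

Now suppose that $\mu(B_R)=O(R^d)$. By approximation we may take $t=1$ and $\eta=e^{-|x|/R}$ in (2.2). Then $|\nabla\eta|=\eta/R$, so the part of the right side where $y^2\le R^2/(2C_0)$ is absorbed by the left side. Therefore
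$$\int e^{-2|x|/R}y^{-m-2}\,d\mu\le CR^{-m-2}\int e^{-2|x|/R}\,d\mu\le CR^{d-m-2}.$$
Letting $R\to\infty$ gives $\mu=0$, so $G$ is empty. ∎

Under the growth hypothesis of Theorem D, the lemma gives $\theta u_1\le u_N$ whenever $m>d-2$ and $0<\theta<2/\sqrt m$. The horizontal direction $e_1$ is arbitrary, so Theorem D follows. ∎

We record some consequences of a bound $|\nabla'u|\le Ku_N$. It implies
$$u(x'+z,x_N+t)\ge u(x',x_N)\qquad\text{whenever }t\ge K|z|.\tag{2.5}$$
Hence $g$ is $K$-Lipschitz, and
$$u(\cdot+te_N)\to M:=\sup u\in(0,\infty]\quad\text{locally uniformly as }t\to\infty.\tag{2.6}$$
If $M<\infty$, passing to the limit in the equation gives $f(M)=0$.

**Lemma 2.2 (sliding).** *Assume $u_N>0$ in $\Omega$ and* (2.6). *Let $D\subset\Omega$ be bounded and open, and let $U\in C^{1,1}(\overline D)$.*

1. *If $\Delta U+f(U)\ge0$ in $D$, $U<M$ on $\overline D$, and $U\le u$ on $\partial D$, then $U\le u$ in $D$.*
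2. *If $\Delta U+f(U)\le0$ and $U>0$ in $D$, and $U\ge u$ on $\partial D$, then $U\ge u$ in $D$.*

*Proof.* In case 1, compare $U$ with $u(\cdot+te_N)$ on $D$. In case 2, compare it with $u(\cdot-te_N)$ on $D\cap(\Omega+te_N)$. The desired ordering holds for large $t$. For every $t>0$ it is strict on the boundary of the comparison set. By the strong maximum principle, no first contact occurs at a positive $t$. Let $t\downarrow0$. ∎

## 3. Monotonicity

**Proposition 3.1.** *In Theorem B, $u_N>0$ in $\Omega$. In Theorem A, either $u_N>0$ in $H$, or $u$ is a periodic function of $x_N$.*

### 3.1. Moving planes

In both settings $u$ is bounded and Lipschitz on $\mathbb R^N$. Write $u^s(x)=u(x',2s-x_N)$ and set
$$\lambda=\sup\{t\ge0:\ u\le u^s\text{ in }\{x_N<s\}\text{ for all }s\le t\}.$$
If $\lambda=\infty$, then $u_N\ge0$, and the strong maximum principle gives $u_N>0$ in $\Omega$ or $u\equiv0$. **For the rest of this section assume $\lambda<\infty$.** In $\{x_N<\lambda\}$ we have $u\le u^\lambda$, and $u$ is nondecreasing in $x_N$.

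There are $\lambda_k\downarrow\lambda$ for which $(u-u^{\lambda_k})_+\mathbf 1_{\{x_N<\lambda_k\}}\not\equiv0$. Divide this function by its supremum and call the result $v_k$. It is continuous, vanishes outside $\Omega\cap\{x_N<\lambda_k\}$, and satisfies $\Delta v_k\ge-L$ in $\mathbb R^N$. Choose $x_k$ with $v_k(x_k)\ge1/2$. The mean value inequality gives $\int_{B_1(x_k)}v_k\ge C^{-1}$.

Translate $u$, $\Omega$ and $v_k$ horizontally so that $x_k'$ becomes the origin, and call the results $u^{(k)}$, $\Omega_k$ and $\tilde v_k$. Along a subsequence,
$$u^{(k)}\to u_\infty\ \text{ locally uniformly},\qquad\mathbf 1_{\Omega_k}\rightharpoonup\chi,\quad\tilde v_k\rightharpoonup\tilde v\ \text{ weakly-}*\text{ in }L^\infty .$$
Here $0\le\tilde v\le\chi$, $\tilde v\not\equiv0$, and $\tilde v$ is supported in $\{0\le x_N\le\lambda\}$. Moreover $\tilde v\,(u_\infty^\lambda-u_\infty)\le0$, while $u_\infty\le u^\lambda_\infty$ in $\{x_N<\lambda\}$. Therefore $\lambda>0$ and
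$$\{0<x_N<\lambda,\ \chi>0,\ u_\infty=u_\infty^\lambda\}\quad\text{has positive measure.}\tag{3.1}$$

### 3.2. The overdetermined problem

The domains $\Omega_k$ need not converge to an epigraph. We use a conservation law in place of such compactness. The field
$$S[u]=\big(\tfrac12|\nabla u|^2-F(u)\big)e_N-u_N\nabla u$$
is divergence free wherever $u$ solves the equation. On $\partial\Omega$ we have $S[u]\cdot\nu=-\frac12c^2\nu_N$. Hence
$$\operatorname{div}\big(S[u]+\tfrac12c^2\mathbf 1_\Omega\,e_N\big)=0\quad\text{in }\mathcal D'(\mathbb R^N).\tag{3.2}$$

Let $Q_r=B'_r(p')\times(p_N-r,p_N+r)$, where $r\le1$ and $p_N+r\le\lambda$. Let $\eta(x')$ be a standard cutoff between $B'_r(p')$ and $B'_{2r}(p')$. Let $\kappa(x_N)$ equal $1$ below $p_N-r$, equal $0$ above $p_N+r$, and be affine in between. Testing (3.2) with $\eta\kappa$ gives
$$\int_{\{|x_N-p_N|<r\}}\big(S[u]\cdot e_N+\tfrac12c^2\mathbf 1_\Omega\big)\eta=-2r\int\kappa\,u_N\nabla'u\cdot\nabla'\eta .\tag{3.3}$$
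In this region $u_N\ge0$, $|\nabla u|\le C$ and $S[u]\cdot e_N\ge-C(u_N+u)$. Integrating $u_N$ along vertical lines, we get
$$|\Omega\cap Q_r|\le Cr^{N-1}\sup_{Q_{2r}}u .$$

The same bound holds for the translates, so $\int_{Q_r}\chi\le Cr^{N-1}\sup_{Q_{2r}}u_\infty$. At almost every zero $p$ of the Lipschitz function $u_\infty$, the right side is $o(r^N)$. Thus
$$\chi=\mathbf 1_{\{u_\infty>0\}}\quad\text{a.e. in }\{x_N<\lambda\}.$$
On $\{u_\infty>0\}$ the gradients $\nabla u^{(k)}$ converge, by interior estimates. Also $|S[u^{(k)}]|\le C\mathbf 1_{\Omega_k}$. It follows that $S[u^{(k)}]\to S[u_\infty]$ in $L^1_{\rm loc}(\{x_N<\lambda\})$, and so
$$\operatorname{div}S[u_\infty]+\tfrac12c^2\,\partial_N\mathbf 1_{\{u_\infty>0\}}=0\quad\text{in }\{x_N<\lambda\}.\tag{3.4}$$

By (3.1) there is a point $p$ with $p_N<\lambda$ and $u_\infty^\lambda(p)=u_\infty(p)>0$. Choose a ball $B'\ni p'$ with $u_\infty>0$ on $\overline{B'}\times\{p_N\}$. For large $k$, the epigraph $\Omega_k$ contains $B'\times[p_N,\infty)$. Hence $u_\infty^\lambda$ is a nonnegative $C^2$ solution in the whole cylinder $\mathcal C=B'\times(-\infty,\lambda)$.

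By monotonicity, the open set $D=\mathcal C\cap\{u_\infty>0\}$ contains $B'\times[p_N,\lambda)$ and is connected. The strong maximum principle gives $u_\infty=u_\infty^\lambda$ in $D$. On $\mathcal C\cap\partial D$ the nonnegative function $u^\lambda_\infty$ vanishes, and therefore so does its gradient.

Thus $S[u_\infty]=\mathbf 1_DS[u_\infty^\lambda]$ is locally Lipschitz and divergence free in $\mathcal C$. By (3.4), $\partial_N\mathbf 1_D=0$ in $\mathcal C$. This is impossible, since $D$ is nonempty and does not meet $\{x_N<0\}$. This proves the first assertion of Proposition 3.1.

### 3.3. The half-space

By (E1) we may assume $f(0)<0$. We write $y=x_N$. Let $\psi$ solve
$$\psi''+f(\psi)=0,\qquad\psi(0)=\psi'(0)=0 .$$
We use the following observation three times.

$(*)$ *A bounded solution of* (D) *that is symmetric about $y=\lambda$ in $\{0\le y\le2\lambda\}$ equals $\psi(y)$.*

Indeed, such a solution attains its minimum $0$ on $\{y=2\lambda\}$, so its gradient vanishes there. By symmetry its gradient vanishes on $\partial H$, and unique continuation applies.

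By (3.1), the strong maximum principle and $(*)$, we have $u_\infty=\psi$ in $H$. So $\psi$ is even about $0$ and about $\lambda$, hence periodic, and $\psi'\ge0$ on $[0,\lambda]$. Fix a Borel representative of $f'$ with $|f'|\le L$, and put $V_0=f'(\psi)$. Then $\psi'$ is a nontrivial solution of $\xi''+V_0\xi=0$. Therefore
$$\psi'>0\ \text{ on }(0,\lambda),\qquad\psi''(0)>0>\psi''(\lambda).$$

Put
$$w=u^\lambda-u,\qquad v=u-\psi,\qquad b(x')=u_N(x',\lambda),\qquad b_0(x')=u_N(x',0)\ge0 .$$
If $w\equiv0$ in $\{0<y<\lambda\}$, then $u=\psi$ by $(*)$ and we are done. So assume that $w>0$ in this strip. We will reach a contradiction.

Hopf's lemma gives $b=-\frac12w_N(\cdot,\lambda)>0$. Together with the interior and boundary Harnack inequalities, it gives, for each $s\in(0,\lambda)$,
$$C_s^{-1}(\lambda-y)\,b(z)\le w(x',y)\le C_s(\lambda-y)\,b(z)\qquad(|x'-z|\le1,\ s\le y\le\lambda).\tag{3.5}$$
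Since $u_\infty=\psi$, elliptic estimates give
$$b(x_k'+\cdot)\to0\quad\text{locally uniformly.}\tag{3.6}$$

In the strip we have $\Delta v+V_1v=0$ and $\Delta w+V_2w=0$, where
$$V_1=\int_0^1f'(\psi+tv)\,dt,\qquad V_2=\int_0^1f'(u+tw)\,dt .$$
Let $\omega(x')=\int_0^\lambda(|V_1-V_0|+|V_2-V_0|)\,dy$. We claim that
$$b(z_j)\to0\quad\Longrightarrow\quad\omega(z_j)\to0.\tag{3.7}$$
If $b(z_j)\to0$, every limit of the translates of $u$ by $z_j$ is symmetric, by Hopf's lemma. By $(*)$, $u(z_j,\cdot)\to\psi$ in $C^1[0,2\lambda]$.

It remains to note that $\psi_j\to\psi$ in $C^1[0,\lambda]$ implies $f'(\psi_j)\to f'(\psi)$ in $L^1(0,\lambda)$. To see this, restrict to a compact subinterval of $(0,\lambda)$, where $\psi_j'$ is bounded below by a positive constant. Then approximate $f'$ in $L^1_{\rm loc}$ by continuous functions and change variables. This proves (3.7).

We now show that $b$ must decay exponentially inside a region where it is small, and also that it cannot decay that fast.

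**Step 1.** *There are $\kappa,\delta,C>0$ such that*
$$b(z)\le C\int_{\{b\ge\delta\}}e^{-\kappa|x'-z|}\,dx'\qquad\text{for all }z.\tag{3.8}$$

Let $a(x')=\max_{0\le y\le\lambda}|v(x',y)|$. For every $\gamma>0$ there is $C_\gamma$ with
$$a(x')\le\gamma\int_{B_1'(x')\times(0,3\lambda/2)}|v|+C_\gamma\int_{B'_1(x')}b_0\qquad\text{for all }x'.\tag{3.9}$$
Otherwise, a sequence $v(x_j'+\cdot,\cdot)/a(x'_j)$ would be bounded in $L^1(B_1'\times(0,3\lambda/2))$, with normal derivatives tending to zero in $L^1(B_1'\times\{0\})$. A subsequence would converge in $C^1_{\rm loc}(B_1'\times[0,3\lambda/2))$ to a nonzero function $\hat v$ with $|\Delta\hat v|\le L|\hat v|$ and zero Cauchy data. This contradicts unique continuation.

For $\lambda\le y\le3\lambda/2$ we have $v(x',y)=(v+w)(x',2\lambda-y)$. So $|v|\le a+Cb$ there, by (3.5). Let
$$\eta(x')=\exp\big(-\kappa\sqrt{1+|x'-z|^2}\big),\qquad0<\kappa\le1 .$$
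Integrate (3.9) against $\eta$ and take $\gamma$ small. Since $a$ is bounded, we may absorb the term containing $a$ on the right. This gives
$$\int a\eta\le C_1\int(b+b_0)\eta,\tag{3.10}$$
with $C_1$ independent of $\kappa$ and $z$.

Let $\xi''+V_0\xi=0$ with $\xi(\lambda)=1$ and $\xi'(\lambda)=0$. The Wronskian of $\xi$ and $\psi'$ is constant, so $\xi(0)\psi''(0)=\psi''(\lambda)$. Hence $\xi(0)<0$. Two integrations by parts give
$$b+|\xi(0)|\,b_0=-\Delta'\int_0^\lambda v\xi\,dy+\int_0^\lambda(V_0-V_1)v\xi\,dy .$$
Since $|\Delta'\eta|\le N\kappa\eta$, it follows that
$$\int(b+b_0)\eta\le C_2\int(\kappa+\omega)\,a\eta,$$
with $C_2$ independent of $\kappa$ and $z$.

Fix $\kappa\le\min\{1,(4C_1C_2)^{-1}\}$. By (3.7), choose $\delta$ so that $\omega\le\kappa$ on $\{b<\delta\}$. Using (3.10) and the boundedness of $\omega a$, we obtain $\int b\eta\le C\int_{\{b\ge\delta\}}\eta$. Finally, (3.5) gives $b(z)\le C\int b\eta$. This proves (3.8).

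**Step 2.** *For this $\kappa$,*
$$\int b(x')\,e^{-\kappa|x'-z|/2}\,dx'\le Cb(z)\qquad\text{for all }z.\tag{3.11}$$

Let $\varphi>0$ be the first Dirichlet eigenfunction of $-d^2/dy^2-V_0$ on $(s,\lambda)$, with eigenvalue $\ell_s$. On $(0,\lambda)$ the first eigenfunction is $\psi'$, with eigenvalue $0$. Hence $\ell_s\to0$ as $s\to0$. Fix $s$ with $\ell_s<\kappa^2/16$.

Put $A(x')=\int_s^\lambda w\varphi\,dy$. By (3.5), $A$ is comparable to $b$, and
$$\Delta'A=-w(x',s)\varphi'(s)+\ell_sA+\int_s^\lambda(V_0-V_2)w\varphi\,dy\le(\ell_s+C\omega)A .$$
By (3.7), for small $\delta'>0$ the function $\tilde A=\min(A,\delta')$ satisfies $\Delta'\tilde A\le(\kappa/4)^2\tilde A$ weakly in all of $\mathbb R^n$. Consequently its mean over $\partial B'_r(z)$ is at most $e^{\kappa r/4}\tilde A(z)$. Since $b$ is bounded, $\tilde A$ is also comparable to $b$. Integration in $r$ gives (3.11).

**Conclusion.** Let $R(z)=\operatorname{dist}(z,\{b\ge\delta\})$. By (3.8) and (3.11),
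$$b(z)\le Ce^{-\kappa R(z)/2}\,b(z).$$
Since $b>0$, the function $R$ is bounded. This contradicts (3.6), and Proposition 3.1 is proved. ∎

## 4. Proof of Theorem A

In this section $u$ is as in Theorem A or B, and $u_N>0$ in $\Omega$. Its gradient is bounded, so Theorem D applies with $d=N$. Thus (2.5) and (2.6) hold, and $f(M)=0$. Define
$$W(t)=F(M)-F(t).$$
At this point Theorem A already follows from [1]. We give a direct argument because Theorem B needs the same two lemmas.

**Lemma 4.1.** *We have $W>0$ on $(0,M)$. If $\Omega=H$, then $u_N\le\sqrt{2W(0)}$ on $\partial H$.*

*Proof.* The function $\bar u(y)=\sup_{x'}u(x',y)$ is Lipschitz and nondecreasing. It vanishes at $0$, is positive for $y>0$, and tends to $M$.

For each $y_0>0$, some limit $\tilde u$ of horizontal translates of $u$ touches $\bar u$ from below at $(0,y_0)$. It solves the equation near that point, and $\Delta'\tilde u(0,y_0)\le0$. Hence $\bar u''\ge-f(\bar u)$ on $(0,\infty)$ in the viscosity sense, and so in distributions.

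As $\bar u'\ge0$, the function $\frac12(\bar u')^2-W(\bar u)$ is nondecreasing. Its limit at infinity is $0$. Therefore
$$(\bar u')^2\le2W(\bar u)\quad\text{a.e. on }(0,\infty).$$
This gives $W\ge0$ on $[0,M]$, and also the last assertion.

If $W(t_0)=0$ with $0<t_0<M$, then $W'(t_0)=0$. Thus $|\bar u'|\le\sqrt L\,|\bar u-t_0|$. Since $\bar u$ takes the value $t_0$, Gronwall's lemma forces $\bar u\equiv t_0$, which is absurd. ∎

**Lemma 4.2.** *Suppose $W(0)>0$. For every large $\rho$ there is a nondecreasing $\beta\in C^{1,1}[0,\rho]$, with $\beta(0)=0$, such that $U_Y(x)=\beta(\rho-|x-Y|)$ has the following properties. The constant $C$ is independent of $\rho$.*

1. *If $B_\rho(Y)\subset\Omega$, then $u\ge U_Y$ in $B_\rho(Y)$.*
2. *$\beta'(0)\ge\sqrt{2W(0)}-C/\rho$, and $\beta(\rho)\to M$ as $\rho\to\infty$.*
3. *Where $0\le\rho-|x-Y|\le5$, we have $\beta'\ge C^{-1}$ and $0\le\Delta U_Y+f(U_Y)\le C/\rho$.*

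*Proof.* Put $\Lambda=\max_{[0,M]}\sqrt{2W}$, $\varepsilon=2N\Lambda/\rho$ and $W_\varepsilon(t)=W(t)-\varepsilon(M-t)$. For $a\in(0,\varepsilon)$, let $t_a\in(0,M)$ be the first point where $W_\varepsilon=a$. Set
$$T_a=\int_0^{t_a}\big(2(W_\varepsilon-a)\big)^{-1/2}dt .$$
Fubini's theorem gives $\int_0^\varepsilon T_a\,da\le M\sqrt{2\varepsilon}$. So we may fix $a$ with $T_a\le M\sqrt{2/\varepsilon}\le\rho/2$.

On $[0,T_a]$ let $\beta$ be the increasing solution of $\beta'=\sqrt{2(W_\varepsilon(\beta)-a)}$ with $\beta(0)=0$. Put $\beta=t_a$ afterwards. Since $\beta'(T_a)=0$, we have $\beta\in C^{1,1}$.

On $(0,T_a)$ we have $\beta''=\varepsilon-f(\beta)$ and $\beta'\le\Lambda$. In the corresponding shell, therefore,
$$\Delta U_Y+f(U_Y)=\varepsilon-\frac{N-1}{|x-Y|}\,\beta'\in[0,\varepsilon].$$
In the inner ball the left side equals $f(t_a)$. This is at least $\varepsilon$, because $W_\varepsilon'(t_a)\le0$. Lemma 2.2 now gives property 1.

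By Lemma 4.1, $t_a\to M$ as $\rho\to\infty$, and property 2 follows. Finally, $\beta$ converges in $C^1_{\rm loc}[0,\infty)$ to the solution of $\phi'=\sqrt{2W(\phi)}$, $\phi(0)=0$. This solution never reaches $M$, since $f(M)=0$. So $\phi'>0$, and property 3 follows. ∎

Now let $\Omega=H$. If $W(0)=0$, Lemma 4.1 gives $u_N=0$ on $\partial H$. If $W(0)>0$, apply Lemma 4.2 to balls tangent to $\partial H$ and let $\rho\to\infty$. In both cases $u_N=\sqrt{2W(0)}$ on $\partial H$, so $u$ depends only on $x_N$. Together with Proposition 3.1, this proves Theorem A. ∎

## 5. Proof of Theorem B

We keep the notation of Section 4. By Theorem A it suffices to prove $g\equiv0$. We know that $g$ is $K$-Lipschitz and $\inf g=0$. Write $\nu=\nabla u/|\nabla u|$ on $\overline\Omega$.

**Step 1: $2W(0)=c^2$.** Identity (3.3) holds at every height $p_N$ and for every $\eta\in C_c^1(\mathbb R^n)$. Let $p_N\to\infty$ and use (2.6). Since $\int u_N\,dx_N=M$ on each vertical line, we get
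$$\Big|\big(\tfrac12c^2-F(M)\big)\int\eta\,dx'\Big|\le CM\int|\nabla'\eta|\,dx'.$$
Dilating $\eta$ gives $\frac12c^2=F(M)=W(0)$.

In particular Lemma 4.2 applies. It shows that $u\to M$, and hence $\nabla u\to0$, uniformly as $\operatorname{dist}(x,\partial\Omega)\to\infty$.

**Step 2: $g$ is small on average.** We first prove Modica's inequality [18],
$$P:=|\nabla u|^2-2W(u)\le0 .$$
For overdetermined problems with $f\in C^1$, this inequality and its consequence for the mean curvature are due to Ruiz, Sicbaldi and Wu [20]. We include a short proof for our setting.

We have $P=0$ on $\partial\Omega$, and
$$\Delta P=2|D^2u|^2-2f(u)^2,\qquad\partial_\nu P=2|\nabla u|\,(u_{\nu\nu}+f(u)),$$
where $u_{\nu\nu}=D^2u(\nu,\nu)$. Since $|D^2u|^2\ge u_{\nu\nu}^2$,
$$\Delta P+2f(u)|\nabla u|^{-2}\,\nabla u\cdot\nabla P\ge0 .$$

Suppose $\Sigma=\sup P>0$. The drift is bounded on $\{P>\Sigma/2\}$, because $W\ge0$. Let $Q=\min(\Sigma-P,\Sigma/2)$, extended by $\Sigma/2$ outside $\Omega$. Then $Q$ is a nonnegative weak supersolution on $\mathbb R^N$ of an operator $\Delta+B\cdot\nabla$ with $B$ bounded.

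By Step 1 and the Lipschitz bound on $g$, there is $R$ such that $Q=\Sigma/2$ on $B_1(x+Re_N)$ for every $x\in\Omega$. The weak Harnack inequality gives $\inf Q>0$, contradicting the definition of $\Sigma$. Hence $P\le0$.

On $\partial\Omega$ we now have $0\ge\partial_\nu P=-2c^2\operatorname{div}\nu$. Equivalently,
$$\operatorname{div}\Big(\frac{\nabla g}{\sqrt{1+|\nabla g|^2}}\Big)\le0\quad\text{in }\mathbb R^n .$$
So $g\ge0$ is a supersolution of a uniformly elliptic equation in divergence form. The weak Harnack inequality [16, Theorem 8.18] gives
$$R^{-n}\int_{B_R'}g\le C\inf_{B_R'}g\longrightarrow0\qquad(R\to\infty).\tag{5.1}$$

The last two steps turn (5.1) into a pointwise statement. They are a discrete version of the contact set argument used by Savin [21].

**Step 3: slopes at contact points.** Call $\xi\in\mathbb R^n$ a *$\rho$-contact point* if some ball $B_\rho(Y)\subset\Omega$ has $X=(\xi,g(\xi))$ on its boundary. We claim that there are $r_0,C_1>0$ such that, for large $\rho$ and any $\rho$-contact points $\xi,\tilde\xi$,
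$$|\xi-\tilde\xi|\le r_0\quad\Longrightarrow\quad|\nabla g(\xi)-\nabla g(\tilde\xi)|\le C_1/\rho.\tag{5.2}$$

Let $v=u-U_Y$ in the convex set $D=B_\rho(Y)\cap B_5(X)$. By Lemma 4.2 and Step 1,
$$v\ge0,\qquad-C/\rho\le\Delta v+Vv\le0,\qquad v(X)=0,\qquad\partial_\nu v(X)\le C/\rho,$$
where $|V|\le L$. Hopf's barrier in the ball $B_1(X+\nu(X))\subset D$ gives
$$\inf_{B_{1/2}(X+\nu(X))}v\le C/\rho .$$

Put $r=\frac14(1+K^2)^{-1/2}$. Since $\nu_N(X)\ge4r$, the set $D$ contains $B_{3r}(X+e_N)$ when $\rho$ is large. The Harnack inequality with right-hand side and the interior gradient estimate give $|\nabla v|\le C/\rho$ in $B_{2r}(X+e_N)$.

In that ball $|\nabla U_Y|\ge C^{-1}$, and the direction of $\nabla U_Y$ differs from $\nu(X)=(Y-X)/\rho$ by at most $C/\rho$. Therefore
$$|\nu(x)-\nu(X)|\le C/\rho\qquad\text{for }x\in B_{2r}(X+e_N).$$
If $r_0$ is small, the balls associated with $\xi$ and $\tilde\xi$ intersect. This proves (5.2).

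**Step 4: counting contact points.** Suppose $g\not\equiv0$, and let $m(R)=\max_{\overline{B_R'}}g$. For large $R$ we have $0<m_0\le m(R)\le CR$. Since $m(R)R^{-3/2}\to0$, there are arbitrarily large $R$ such that
$$m(tR)\le t^{3/2}m(R)\qquad\text{for all }t\ge1.\tag{5.3}$$
Fix such an $R$. Put $m=m(R)$ and $\rho=R^2/m\ge R/C$. Choose $\bar\xi\in\overline{B'_R}$ with $g(\bar\xi)=m$.

For $z\in B'_R(\bar\xi)$, let $\xi(z)$ be a maximum point over $\mathbb R^n$ of
$$\xi\mapsto g(\xi)-\frac{|\xi-z|^2}{2\rho}.$$
Testing with $\bar\xi$ shows that the maximum is at least $m/2$. Hence
$$g(\xi(z))\ge m_0/2,\qquad|\xi(z)-z|^2\le2R^2\,g(\xi(z))/m .$$
By (5.3), the second inequality gives $|\xi(z)|\le C_2R$ for an absolute constant $C_2$.

At $\xi(z)$, a paraboloid with Hessian $I/\rho$ touches $g$ from above and lies above $g$ everywhere. The tangent lower hemisphere of radius $\rho$ has Hessian at least $I/\rho$, so it lies above this paraboloid. Thus $\xi(z)$ is a $\rho$-contact point.

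We also have $z=\xi(z)-\rho\nabla g(\xi(z))$. By (5.2),
$$|z-\tilde z|>r_0+C_1\quad\Longrightarrow\quad|\xi(z)-\xi(\tilde z)|>r_0 .$$
Let $z$ range over a lattice of spacing larger than $r_0+C_1$. We obtain at least $R^n/C$ points of $\overline{B'_{C_2R}}$, at mutual distances greater than $r_0$, at which $g\ge m_0/2$. Since $g$ is Lipschitz and nonnegative,
$$\int_{B'_{C_2R+1}}g\ge R^n/C .$$
This contradicts (5.1). Hence $g\equiv0$, and Theorem B is proved. ∎

## 6. Proof of Theorem C

We may assume $u\not\equiv0$. Then $u_N>0$ by the strong maximum principle, so $u$ is stable. Put $a=\inf_Hu/x_N$.

**Step 1: blow-down.** The function $v=u-ax_N$ is nonnegative and superharmonic. For every such function, the mean value inequality and Hopf's barrier give
$$\int_Qv\le C_Q\inf_{B_{1/2}(e_N)}v\le C_Q'\,\frac{v(p)}{p_N}$$
for compact $Q\subset H$ and $p\in H\cap B_{1/4}$.

Fix any $p\in H$, and apply this to $v(R\,\cdot)/R$ at the point $p/R$, with $R$ large. Since $\inf_Hv/x_N=0$, we conclude that
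$$u(R\,\cdot)/R\to ax_N\quad\text{in }L^1_{\rm loc}(H).\tag{6.1}$$
As $u_N>0$, it follows that $\int_{B_{2R}}u\le CR^{N+1}$ for large $R$.

**Step 2: the gradient estimate.** Let $\mu$ be the measure of Section 2, with $m=N$ and $\theta=N^{-1/2}$. It is finite on bounded sets. Let $R\le r<s\le2R$ and $t=\varepsilon(s-r)$. Apply (2.2) to a cutoff between $B_r$ and $B_s$. For a fixed small $\varepsilon$ this gives
$$\mu(B_r\cap\{x_N<t\})\le C\varepsilon^2\mu(B_s)\le\tfrac12\mu(B_s).$$

Cover $B_r\cap\{x_N\ge t\}$ by balls of radius $t/4$, centered in this set, whose doubles have bounded overlap. Applying (E3) in each ball and using Step 1, we get
$$\mu(B_r)\le\tfrac12\mu(B_s)+C(s-r)^{-N-2}R^{2N+2}.$$
Iterate this along the radii $r_i=(2-\gamma^i)R$, where $\frac12<\gamma^{N+2}<1$. The result is $\mu(B_R)\le CR^N$. Lemma 2.1, applied in each horizontal direction, gives $|\nabla'u|\le\sqrt N\,u_N$.

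Thus (2.5) and (2.6) hold. By Theorem A we may assume $M=\infty$. By (2.5), for each $\delta>0$ the value $u(x)$ is at most the mean of $u$ over a ball of radius $\delta|x|/C$ centered at $x+\delta|x|e_N$. Together with (6.1), this gives
$$ax_N\le u(x)\le ax_N+o(|x|)\qquad(x\in H,\ |x|\to\infty).\tag{6.2}$$

**Step 3: the boundary derivative.** We show that
$$u_N(0)^2=a^2+2F(\infty).\tag{6.3}$$
The origin is an arbitrary point of $\partial H$. So (6.3) makes $u_N$ constant on $\partial H$, which proves the theorem.

For $\sigma=\pm1$, $p>0$ and large $\rho$, put $d(x)=\sigma(\rho-|x-\sigma\rho e_N|)$. Let $\beta(s)$ solve
$$\beta''-\frac{\sigma(N-1)}{\rho-\sigma s}\beta'+f(\beta)=0,\qquad\beta(0)=0,\quad\beta'(0)=p .$$
Then $U=\beta(d)$ solves $\Delta U+f(U)=0$, with $U(0)=0$ and $U_N(0)=p$.

First take $\sigma=1$, and let $p^2/2\in(0,F(\infty))$ be a regular value of $F$. For $\rho=\infty$, the function $\beta$ increases to a nondegenerate maximum in finite time. The same is therefore true for large $\rho$. Continue $\beta$ as a constant after this maximum.

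Since $f\ge0$, we obtain a $C^{1,1}$ subsolution in $B_\rho(\rho e_N)$ that vanishes on the boundary. Lemma 2.2 gives $u_N(0)\ge p$. Regular values of $F$ are dense, so
$$2F(\infty)\le u_N(0)^2<\infty.\tag{6.4}$$

Next let $b>0$ with $b\ne a$. Take $p^2=b^2+2F(\infty)$ and $\sigma=\operatorname{sign}(a-b)$. Put $R=\varepsilon\rho$, with $\varepsilon$ small. Gronwall's lemma, applied to $(\beta')^2+2F(\beta)$, gives
$$(\beta')^2=b^2+2\big(F(\infty)-F(\beta)\big)+O(\varepsilon)\quad\text{on }[0,R].$$
In particular $\beta'\ge b/2$ there. Hence, as $\rho\to\infty$,
$$|\beta(s)-bs|\le C\varepsilon s+o(R)\qquad(0\le s\le R).$$

Fix $\varepsilon$ with $C\varepsilon<|a-b|/2$, and let $D=B_R\cap H\cap\{d>0\}$. For large $\rho$, we use (6.2) to compare $U$ and $u$ on $\partial D$.

- If $b<a$, then $x_N\ge\max(d,\varepsilon R/2)$ on $\partial D\cap\partial B_R$, so $U\le u$ there. On the rest of $\partial D$ we have $U=0$. Lemma 2.2 gives $u_N(0)\ge p$.
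- If $b>a$, then $d\ge\max(x_N,\varepsilon R/3)$ on $\partial D\cap\partial B_R$, so $U\ge u$ there. On the rest of $\partial D$ we have $u=0$. Lemma 2.2 gives $u_N(0)\le p$.

Letting $b\to a$, and using (6.4) when $a=0$, we obtain (6.3). ∎
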